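\documentclass{amsart}
\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem{quest}[thm]{Question}

\DeclareMathOperator{\Tr}{Tr}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Catalysis for noncommuting pairs in the trace class ideal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
When can a quantum channel send a pair $(A_1,A_2)$ of density operators to another pair, with the help of a third pair which has to be returned unchanged? We show that, for trace class catalysts and up to closure in the trace norm, this happens exactly when the traces $\Tr|A_1^{\alpha/2z}A_2^{(1-\alpha)/2z}|^{2z}$ of the two pairs are ordered for all $0<\alpha<1$ and $z\geq\max(\alpha,1-\alpha)$. Thus the $\alpha$-$z$ R\'enyi divergences form a complete set of ``second laws'', without any assumption on commutation, supports or dimension. With finite rank catalysts the statement is false, already for $2\times2$ matrices.
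\end{abstract}

\maketitle

\section{Introduction}

All Hilbert spaces in this paper are separable. A \emph{state} is a positive element of the trace class $\mathcal{L}_1$ with trace one, and a \emph{channel} is a completely positive trace preserving map. A \emph{pair} $A=(A_1,A_2)$ consists of two states on the same space $H_A$. Tensor products, sums and direct sums of pairs are taken componentwise. We say that a pair $B$ is majorized by a pair $A$ (written $B\prec A$) if there is a channel $\Lambda$ such that
$$\Lambda(A_1)=B_1,\qquad \Lambda(A_2)=B_2.$$
When $A_2=B_2$ is the normalized identity matrix, this is the Hardy--Littlewood majorization of $B_1$ by $A_1$. When $A_2=B_2$ is a Gibbs state, it is the basic order of quantum thermodynamics with Gibbs-preserving maps.

It may happen that $B\otimes C\prec A\otimes C$ although $B$ is not majorized by $A$. This is the phenomenon of \emph{catalysis}, discovered in \cite{JP}. A catalyst with $C_1C_2=0$ makes every transformation possible and has to be excluded. The natural obstructions to catalysis are traces of products of powers. Set
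$$\cR=\{(\alpha,z):\ 0<\alpha<1,\ \max(\alpha,1-\alpha)\leq z<\infty\},$$
$$Q_{\alpha,z}(A)=\Tr\big|A_1^{\alpha/2z}A_2^{(1-\alpha)/2z}\big|^{2z},\qquad(\alpha,z)\in\cR.$$
The quantity $D_{\alpha,z}(A_1\|A_2)=\frac1{\alpha-1}\log Q_{\alpha,z}(A)$ is the $\alpha$-$z$ R\'enyi divergence \cite{AD}. We are interested in the relation between two conditions.
\begin{enumerate}[{\rm (i)}]
\item There is a pair $C$ with $C_1C_2\neq0$ and $B\otimes C\prec A\otimes C$.
\item The inequality $Q_{\alpha,z}(B)\geq Q_{\alpha,z}(A)$ holds for every $(\alpha,z)\in\cR$.
\end{enumerate}
Condition (i) implies (ii). Indeed, $Q_{\alpha,z}$ is multiplicative under tensor products, $0<Q_{\alpha,z}(C)\leq1$ by H\"older's inequality, and we have the data processing inequality
\begin{equation}\label{dpi}
B\prec A\quad\Longrightarrow\quad Q_{\alpha,z}(B)\geq Q_{\alpha,z}(A),\qquad(\alpha,z)\in\cR
\end{equation}
(see \cite{Hiai,AD,Zhang} for matrices, and Section \ref{section:L1} for the general case).

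For single operators, traces of powers characterize catalysis. In finite dimensions this was shown in \cite{AN,Klimesh,Turgut}. Aubrun, Sukochev and Zanin \cite{ASZ} asked for which operator ideals such a characterization holds up to closure, and proved that it holds in $\mathcal{L}_1$ and fails in $\mathcal{L}_{1,\infty}$. We keep their notation and ask the same question for pairs.

\begin{quest}\label{question}
Given a pair $A$ and a Hilbert space $H$, let ${\rm Catal}(A,H)$ be the set of pairs $B$ on $H$ which satisfy {\rm (i)}, and let ${\rm PM}(A,H)$ be the set of those which satisfy {\rm (ii)}. Does the trace norm closure $\overline{\rm Catal}(A,H)$ equal ${\rm PM}(A,H)$?
\end{quest}

In \cite{ASZ} the second member of every pair is, in effect, the identity operator, and the relevant exponents are larger than $1$. Here both members are in $\mathcal{L}_1$ and the exponents $\alpha$ are smaller than $1$. The essential difference is that a noncommuting pair is not determined by eigenvalues, so that the problem no longer reduces to sequences.

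Earlier characterizations of catalysis for pairs assume some commutative structure. For commuting pairs of matrices, the answer is given by the classical R\'enyi divergences; these are the second laws of \cite{BHNOW} (see also \cite{MPST,FFHT}). Rubboli \cite{Rubboli} treats a commuting source and an arbitrary target with finite-dimensional catalysts. His conditions involve the geometric R\'enyi divergences, which lie outside the $\alpha$-$z$ family. The closest result to ours is due to Verhagen, Tomamichel and Haapasalo \cite{VTH}. They answer Question \ref{question} positively when both pairs are finite direct sums of pairs of operators of rank at most one, under a non-parallelism assumption on $A$ and a noncommutation assumption on $B$. They also show that no open set of parameters can be omitted from (ii). General pairs are left open in \cite{VTH,Verhagen}. The method used there requires a list of all the monotones which are additive under direct sums and multiplicative under tensor products, and it obtains this list from the block structure. (For the different order of relative submajorization, the corresponding list was found in \cite{PVW}.)

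We show that the answer to Question \ref{question} is always positive. Write $D(\rho\|\sigma)=\Tr\rho(\log\rho-\log\sigma)$ for the relative entropy. We call a pair $C$ \emph{tame} if $C_1,C_2$ are injective and $D(C_1\|C_2)$, $D(C_2\|C_1)$ are finite. We call it \emph{regular} if it consists of invertible matrices. For a regular pair $A$ we also set
$$Q_{\alpha,\infty}(A)=\lim_{z\to\infty}Q_{\alpha,z}(A)=\Tr\exp\big(\alpha\log A_1+(1-\alpha)\log A_2\big).$$
Our results are the following.

\begin{thm}\label{main}
For every pair $A$ and every Hilbert space $H$, we have
$${\rm PM}(A,H)=\overline{\rm Catal}(A,H).$$
This remains true if only tame catalysts are allowed.
\end{thm}

For matrices, no closure is needed when the inequalities are strict.

\begin{thm}\label{exact}
Let $A,B$ be regular pairs such that
$$Q_{\alpha,z}(B)>Q_{\alpha,z}(A),\qquad 0<\alpha<1,\quad\max(\alpha,1-\alpha)\leq z\leq\infty,$$
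$$D(B_1\|B_2)<D(A_1\|A_2),\qquad D(B_2\|B_1)<D(A_2\|A_1).$$
Then $B\otimes C\prec A\otimes C$ for some tame pair $C$.
\end{thm}

Finite rank catalysts are enough for the $\mathcal{L}_1$ theorem of \cite{ASZ} and for the results of \cite{VTH}. They are not enough here.

\begin{thm}\label{finite}
There is a pair $A$ of $2\times2$ matrices with the following property. Whenever $\dim H\geq2$, the pairs on $H$ which satisfy {\rm (i)} with a finite rank catalyst are not dense in ${\rm PM}(A,H)$.
\end{thm}

An injective state is the Gibbs state of a Hamiltonian with a finite partition function. A tame catalyst is therefore a thermodynamic system in a state of finite free energy, and we obtain the second laws for states with arbitrary coherence between energy levels.

\begin{cor}\label{laws}
Let $\rho,\rho',\gamma$ be states on a finite-dimensional space, with $\gamma$ invertible. The following are equivalent.
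\begin{enumerate}[{\rm (a)}]
\item $D_{\alpha,z}(\rho'\|\gamma)\leq D_{\alpha,z}(\rho\|\gamma)$ for every $(\alpha,z)\in\cR$.
\item For every $\eps\in(0,1)$, there are a tame pair $C$ and a channel which fixes $\gamma\otimes C_2$ and sends $\rho\otimes C_1$ to $((1-\eps)\rho'+\eps\gamma)\otimes C_1$.
\end{enumerate}
\end{cor}

Theorem \ref{main} and Corollary \ref{laws} follow from Theorem \ref{exact} by approximation, which is carried out in Section \ref{section:L1}. The proof of Theorem \ref{exact} does not classify monotones. It has two parts. First, we convert $A^{\otimes n}$ exactly into $B^{\otimes n}$ at the cost of one pair of $2\times2$ matrices, which are close to each other and extremely close to rank one projections. Second, we produce every such auxiliary pair from one fixed commuting pair, by means of a catalyst which is an infinite tensor product. Both parts use a convex set of operators introduced in Section \ref{section:overlap}. They are stated and combined in Section \ref{section:proof}, where Theorem \ref{finite} is also deduced, and they are proved in Sections \ref{section:sample} and \ref{section:catalyst}.

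\section{The case of $\mathcal{L}_1$: reduction to matrices}\label{section:L1}

On a given Hilbert space, fix finite rank projections $P_k\uparrow1$ with $P_1$ of rank one. The channels
$$\Pi_k(X)=P_kXP_k+\Tr((1-P_k)X)P_1$$
converge pointwise to the identity of $\mathcal{L}_1$, and $\Pi_k\Pi_{k+1}=\Pi_k$.

Each $Q_{\alpha,z}$, $(\alpha,z)\in\cR$, is continuous in the trace norm. This follows from H\"older's inequality and from the Birman--Koplienko--Solomyak inequality $\|X^s-Y^s\|_{1/s}\leq\|X-Y\|_1^s$ for $X,Y\geq0$ and $0<s\leq1$ (see \cite{Ando88}). Applying the matrix case of \eqref{dpi} to $\Pi_kA$ and $\Pi_k\Lambda\Pi_kA$, we obtain \eqref{dpi} in general. It also follows that ${\rm PM}(A,H)$ is closed, and hence contains $\overline{\rm Catal}(A,H)$.

We compactify the set of parameters by putting
$$\overline{\cR}=\{(\alpha,z):\ 0\leq\alpha\leq1,\ \max(\alpha,1-\alpha)\leq z\leq\infty\},\qquad
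\Delta_{\alpha,z}(A)=-\frac{\log Q_{\alpha,z}(A)}{\alpha(1-\alpha)}.$$

\begin{lem}\label{lem:delta}
For a regular pair $A$, the function $\Delta(A)$ extends continuously to $\overline{\cR}$, with $\Delta_{1,z}(A)=D(A_1\|A_2)$ and $\Delta_{0,z}(A)=D(A_2\|A_1)$. At every point of $\overline{\cR}$, it is additive under tensor products, monotone with respect to $\prec$, and strictly positive if $A_1\neq A_2$. For $(\alpha,z)\in\cR$ we have
\begin{equation}\label{boundary}
\Delta_{\alpha,z}\leq\Delta_{\alpha,\infty},\qquad\alpha\Delta_{\alpha,\infty}\leq\Delta_{1,\infty},\qquad(1-\alpha)\Delta_{\alpha,\infty}\leq\Delta_{0,\infty}.
\end{equation}
\end{lem}

\begin{proof}
With $w=1/z$ we have
$$Q_{\alpha,z}(A)=\Tr\exp\Big(\frac1w\log\big(A_2^{(1-\alpha)w/2}A_1^{\alpha w}A_2^{(1-\alpha)w/2}\big)\Big).$$
This is a positive real analytic function of $(\alpha,w)\in\mathbb{R}^2$, equal to $1$ for $\alpha=0$ and $\alpha=1$. Its derivatives in $\alpha$ on these lines are $-D(A_2\|A_1)$ and $D(A_1\|A_2)$, respectively. This proves the first claim. Additivity and monotonicity extend from $\cR$ by continuity. If $A_1\neq A_2$, a measurement sends $A$ to a commuting regular pair with distinct members, for which strict positivity is classical.

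The first inequality in \eqref{boundary} holds because $Q_{\alpha,z}$ is nonincreasing in $z$, by the Araki--Lieb--Thirring inequality \cite{Araki}. The other two follow by taking $\omega=A_1$ and $\omega=A_2$ in the Gibbs variational principle
\begin{equation}\label{gibbs}
-\log Q_{\alpha,\infty}(A)=\min_{\omega}\big(\alpha D(\omega\|A_1)+(1-\alpha)D(\omega\|A_2)\big),
\end{equation}
where $\omega$ runs over all states.
\end{proof}

In this notation, the hypothesis of Theorem \ref{exact} reads $\Delta(B)<\Delta(A)$ on $\overline{\cR}$.

\begin{proof}[Proof of Theorem \ref{main}, assuming Theorem \ref{exact}]
Given a pair $X$, fix an injective state $\sigma$ on $H_X$ and define
$$X^{(k)}_i=\Pi_k\big((1-k^{-1})X_i+k^{-1}\sigma\big),\qquad i=1,2.$$
Then $X^{(k)}$ is a regular pair on $P_kH_X$, we have $X^{(k)}\prec X$, and $X^{(k)}\to X$ in the trace norm. Put $\lambda=1-k^{-2}$ and let $\mathbf{1}$ be the unique pair on $\mathbb{C}$. Since $X_i^{(k)}=\lambda\Pi_k(X_i^{(k+1)})+(1-\lambda)\Pi_k(\sigma)$, we have $X^{(k)}\prec\lambda X^{(k+1)}\oplus(1-\lambda)\mathbf{1}$. Hence
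$$Q_{\alpha,z}(X^{(k)})\geq\lambda Q_{\alpha,z}(X^{(k+1)})+1-\lambda\geq Q_{\alpha,z}(X^{(k+1)})^\lambda,$$
that is,
\begin{equation}\label{gain}
\Delta(X^{(k)})\leq(1-k^{-2})\Delta(X^{(k+1)})\quad\mbox{on }\overline{\cR}.
\end{equation}

Let $B\in{\rm PM}(A,H)$. If $B_1=B_2$, then $B\prec A$. Otherwise, fix any $k$ so large that the members of $B^{(k+1)}$ are distinct. We claim that
\begin{equation}\label{supremum}
\sup_j\Delta(A^{(j)})\geq\Delta(B^{(k+1)})\quad\mbox{on }\overline{\cR}.
\end{equation}
On $\cR$ the left hand side equals $\Delta(A)$, and $\Delta(A)\geq\Delta(B)\geq\Delta(B^{(k+1)})$. The first inequality in \eqref{boundary} now gives $\sup_j\Delta_{\alpha,\infty}(A^{(j)})\geq\Delta_{\alpha,z}(B^{(k+1)})$ for $(\alpha,z)\in\cR$. Letting $z\to\infty$, we obtain \eqref{supremum} at $(\alpha,\infty)$. In the same way, the other two inequalities in \eqref{boundary} give \eqref{supremum} for $\alpha=1$ and $\alpha=0$.

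By \eqref{gain}, \eqref{supremum} and the strict positivity of $\Delta(B^{(k+1)})$, the open sets $\{\Delta(A^{(j)})>\Delta(B^{(k)})\}$ increase with $j$ and cover $\overline{\cR}$. By compactness, one of them equals $\overline{\cR}$. For this $j$, Theorem \ref{exact} provides a tame pair $C$ with
$$B^{(k)}\otimes C\prec A^{(j)}\otimes C\prec A\otimes C.$$
Since $B^{(k)}\to B$, the proof is complete.
\end{proof}

To obtain the implication (a)$\Rightarrow$(b) of Corollary \ref{laws}, run this proof with $A=(\rho,\gamma)$, $B=(\rho',\gamma)$ and $\sigma=\gamma$. For large $k$ we have $P_k=1$ and $((1-\eps)\rho'+\eps\gamma,\gamma)\prec B^{(k)}$. The converse holds because ${\rm PM}(A,H)$ is closed.

\section{Overlap operators}\label{section:overlap}

Inner products are linear in the second variable, $xy^*$ is the operator $\langle y,\cdot\rangle x$, and $\Tr_E$ is the partial trace over a space $E$. The symbol $\|\cdot\|$ denotes the uniform norm of an operator or the norm of a vector.

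\begin{defi}
Let $A,B$ be regular pairs. The set $\cK(A,B)$ of overlap operators consists of all products $V_1^*V_2$, where $E$ is a finite-dimensional Hilbert space and $V_1,V_2:H_A\to H_B\otimes E$ are contractions such that
\begin{equation}\label{dominated}
\Tr_E(V_iA_iV_i^*)\leq B_i,\qquad i=1,2.
\end{equation}
\end{defi}

These operators play the role that Gram matrices play for transformations of pure states \cite{CJW}. For $s,t\in[0,\frac12]$ and an operator $X$ on $H_A$, put
$$\|X\|_{A,s,t}=\|A_1^sXA_2^t\|_{1/(s+t)},\qquad N_{s,t}(A)=\|1\|_{A,s,t}.$$
These norms are continuous in $(s,t)$, and $\|X\|_{A,s,t}\leq\|X\|$ by H\"older's inequality. The substitution $s=\alpha/2z$, $t=(1-\alpha)/2z$ maps $\cR$ onto $(0,\frac12]^2$ and gives $N_{s,t}=Q_{\alpha,z}^{s+t}$.

\begin{lem}\label{lem:K}
Let $A,B,B'$ be regular pairs.
\begin{enumerate}[{\rm (a)}]
\item The set $\cK(A,B)$ is absolutely convex and contains $\cK(A,B\otimes B')$.
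\item Every $X\in\cK(A,B)$ equals $V_1^*V_2$ for some isometries $V_1,V_2$ which satisfy \eqref{dominated} with equality.
\item If $X\in\cK(A,B)$, then $\|X\|_{A,s,t}\leq N_{s,t}(B)$ for all $s,t\in[0,\frac12]$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) We may multiply $V_2$ by any scalar of modulus at most $1$. Convex combinations are realized by the maps $x\mapsto\sqrt\lambda V_ix\oplus\sqrt{1-\lambda}V_i'x$. For the inclusion, make $H_{B'}$ a part of $E$.

(b) The operators $R_i=1-V_i^*V_i$ and $F_i=B_i-\Tr_E(V_iA_iV_i^*)$ are positive, and $\Tr F_i=\Tr(R_iA_i)$. Write $F_i=(\Tr F_i)\sigma_i$ with a state $\sigma_i$. Let $W_i:H_A\to H_B\otimes E_i$ be a Stinespring operator of the completely positive map $Y\mapsto\Tr(R_iY)\sigma_i$, so that $W_i^*W_i=R_i$. The maps $V_i+W_i$, with values in $H_B\otimes(E\oplus E_1\oplus E_2)$, have the required properties.

(c) With the isometries from (b), the pair $(V_1A_1V_1^*,V_2A_2V_2^*)$ majorizes $B$. For $s,t>0$ we have $(V_1A_1V_1^*)^s(V_2A_2V_2^*)^t=V_1A_1^sXA_2^tV_2^*$, so the claim is \eqref{dpi}. The remaining cases follow by continuity.
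\end{proof}

If $1\in\cK(A,B)$, the two isometries in (b) coincide and $B\prec A$. If only a multiple of $1$ close to $1$ is an overlap operator, we need some help. For a large integer $L$, put
\begin{equation}\label{GL}
\theta=L^{-12},\quad\gamma=\begin{pmatrix}1-e^{-L}&0\\0&e^{-L}\end{pmatrix},\quad
J=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\quad G_L=(\gamma,\ e^{\theta J}\gamma e^{-\theta J}).
\end{equation}

\begin{lem}\label{lem:helper}
The following holds for all $L$ larger than an absolute constant. If $A,B$ are regular pairs such that $B_1,B_2\geq e^{-L/2}$ and $(1-\frac18L^{-24})1\in\cK(A,B)$, then $B\prec A\otimes G_L$.
\end{lem}

\begin{proof}
Put $\eps=\theta^2/8$ and $r=\eps e^{-L/2}$. We have $\cos\theta\leq(1-\eps)^2$ and, for large $L$, $r>2e^{-L}$. The unit vectors $\psi_1=(1,0)$ and $\psi_2=e^{\theta J}\psi_1$ satisfy $\langle\psi_1,\psi_2\rangle=\cos\theta$ and $\|G_{L,i}-\psi_i\psi_i^*\|_1=2e^{-L}$. We measure distances between pairs in the norm $\max_i\|\cdot\|_1$.

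Let $B'$ be a pair on $H_B$ at distance at most $r$ from $B$. Then $B_i'\geq(1-\eps)B_i$. Multiplying both contractions by $\sqrt{1-\eps}$, we see that $\cK(A,B')$ contains $(1-\eps)^21$, and hence $(\cos\theta)1$. Let $V_1,V_2$ be the corresponding isometries from Lemma \ref{lem:K}(b). The assignment $x\otimes\psi_i\mapsto V_ix$ preserves inner products, so it defines an isometry on $H_A\otimes\mathbb{C}^2$. The associated channel sends $A_i\otimes\psi_i\psi_i^*$ to $B_i'$. It therefore sends $A\otimes G_L$ to a pair $B''$ at distance at most $2e^{-L}$ from $B'$.

The set $\mathcal{S}$ of pairs on $H_B$ majorized by $A\otimes G_L$ is convex and compact. If $B\notin\mathcal{S}$, there is a real functional $f$ of norm one on pairs of traceless self-adjoint matrices which is negative on $\mathcal{S}-B$. Choose $B'$ as above with $f(B'-B)=r$. Then $f(B''-B)\geq r-2e^{-L}>0$, which is impossible.
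\end{proof}

\section{The case of matrices: the main argument}\label{section:proof}

For $r\geq0$, consider the commuting pair
$$\beta_r=\frac1{1+e^{-r}}\big({\rm diag}(1,e^{-r}),\ {\rm diag}(e^{-r},1)\big).$$
Theorems \ref{exact} and \ref{finite} rest on two lemmas, whose proofs occupy the last two sections.

\begin{lem}\label{lem:sample}
Let $A,B$ be regular pairs with $\Delta(B)<\Delta(A)$ on $\overline{\cR}$. There is $c>0$ such that $(1-e^{-cn})1\in\cK(A^{\otimes n},B^{\otimes n})$ for all large $n$.
\end{lem}

\begin{lem}\label{lem:catalyst}
For every large integer $L$, there is a tame pair $C$ such that $G_L\otimes C\prec\beta_1\otimes C$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{exact}]
By compactness, there is an integer $k$ with $(k+1)\Delta(B)<k\Delta(A)$ on $\overline{\cR}$. Apply Lemma \ref{lem:sample} to $A^{\otimes k}$ and $B^{\otimes(k+1)}$, and then Lemma \ref{lem:helper} with $L=n^2$. We obtain
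$$B^{\otimes(k+1)n}\prec A^{\otimes kn}\otimes G_{n^2}$$
for all large $n$.

Since $A_1\neq A_2$, there are two-outcome measurements which distinguish $A_1^{\otimes N}$ from $A_2^{\otimes N}$ with both errors tending to $0$. The corresponding $2\times2$ stochastic matrices tend to the identity. For large $N$, the product of the stochastic matrix of $\beta_1$ with the inverse of such a matrix is therefore stochastic. Thus $\beta_1\prec A^{\otimes N}$ for some $N$.

Take a large $n\geq N$, put $M=kn+N$, and let $C$ be given by Lemma \ref{lem:catalyst} for $L=n^2$. Then
$$B^{\otimes M}\otimes C\prec A^{\otimes kn}\otimes G_{n^2}\otimes C\prec A^{\otimes kn}\otimes\beta_1\otimes C\prec A^{\otimes M}\otimes C.$$
We finish with the device of \cite{DFLY}. The pair
$$C'=C\otimes\frac1M\bigoplus_{j=0}^{M-1}A^{\otimes j}\otimes B^{\otimes(M-1-j)}$$
is tame. Up to the order of the factors, $A\otimes C'$ and $B\otimes C'$ have $M-1$ summands in common. The remaining ones are $\frac1MA^{\otimes M}\otimes C$ and $\frac1MB^{\otimes M}\otimes C$, respectively. Hence $B\otimes C'\prec A\otimes C'$.
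\end{proof}

\begin{proof}[Proof of Theorem \ref{finite}]
Take $A=\beta_1$. By Lemma \ref{lem:catalyst}, $G_L\in{\rm PM}(A,H)$ for large $L$. We show that $G_L$ cannot be approximated using finite rank catalysts. Composing with a channel which retracts $\mathcal{L}_1(H)$ onto the $2\times2$ matrices, we may assume that $H=\mathbb{C}^2$.

For a pair $X$ of matrices, put $g(X)=\Tr(X_1\#X_2)$, where $\#$ is the geometric mean. Recall that $\#$ is monotone, homogeneous and multiplicative under tensor products, and that $\Phi(X_1\#X_2)\leq\Phi(X_1)\#\Phi(X_2)$ for positive linear maps $\Phi$ (see \cite{Ando79}). We claim that $g(B)\geq g(A)$ if (i) holds with a finite rank catalyst $C$.

Let $P_i$ be the support projection of $C_i$ and put $t=\|P_1P_2\|>0$. Since the ranks are finite, there are unit vectors $v_i=P_iv_i$ with $\langle v_1,v_2\rangle=t$, and a constant $M$ with $v_iv_i^*\leq MC_i$. Iterating (i), we get a channel $\Lambda$ which sends $A^{\otimes n}\otimes C$ to $B^{\otimes n}\otimes C$. Let $V$ be its Stinespring isometry, with values in $H^{\otimes n}\otimes H_C\otimes E$. For a unit vector $x$, put $y_i=V(x\otimes v_i)$. A multiple of $A_i^{\otimes n}\otimes C_i$ dominates $xx^*\otimes v_iv_i^*$, so $y_i$ is fixed by $1\otimes P_i\otimes1$. Since $\langle y_1,y_2\rangle=t$, the contraction $K=1\otimes t^{-1}P_1P_2\otimes1$ satisfies $\langle y_1,Ky_2\rangle=1$, whence $y_1=Ky_2$. So the marginal of $y_1y_1^*$ on $H^{\otimes n}$ is dominated by that of $y_2y_2^*$. Both are states, and therefore they are equal.

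Thus the channel $\Phi(X)=\Tr_{H_C}\Lambda(X\otimes v_iv_i^*)$ does not depend on $i$, and $\Phi(A_i^{\otimes n})\leq MB_i^{\otimes n}$ for $i=1,2$. It follows that $g(A)^n\leq Mg(B)^n$ for all $n$, which proves the claim.

Finally, let $x_i$ be a unit eigenvector of $G_{L,i}$ with eigenvalue $e^{-L}$. We have $\langle x_i,(G_{L,1}\#G_{L,2})x_i\rangle\leq e^{-L/2}$ and $x_1x_1^*+x_2x_2^*\geq1-\cos\theta$. Hence
$$g(G_L)\leq\frac{2e^{-L/2}}{1-\cos\theta}<g(A)$$
for large $L$. It remains to note that $g$ is continuous at the regular pair $G_L$.
\end{proof}

\section{Proof of Lemma \ref{lem:sample}}\label{section:sample}

We first find an overlap operator which is exponentially close to the identity. We then remove the error by means of an asymptotic converse to Lemma \ref{lem:K}(c). In this section, a quantity is called \emph{negligible} if it is at most $e^{-cn}$ for some $c>0$ and all large $n$.

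The first step uses only the parameters with $z=\infty$. It is inspired by the construction in \cite{FBB}, and relies on the universal state of \cite{Hayashi} and on the post-selection technique of \cite{CKR}.

\begin{lem}\label{lem:approx}
Let $A,B$ be regular pairs with $\Delta_{\alpha,\infty}(B)<\Delta_{\alpha,\infty}(A)$ for $0\leq\alpha\leq1$. There are $X_n\in\cK(A^{\otimes n},B^{\otimes n})$ such that $\|1-X_n\|$ is negligible.
\end{lem}

\begin{proof}
\emph{Step 1: a finite covering.} We claim that for every state $\omega$ on $H_A$ there is a state $\omega'$ on $H_B$ such that, for each $i=1,2$,
$$\mbox{either}\quad\omega'=B_i\quad\mbox{or}\quad D(\omega'\|B_i)<D(\omega\|A_i).$$
If $\omega=A_i$, the hypothesis for $\alpha=0,1$ allows us to take $\omega'=B_i$. Otherwise, consider
$$\alpha\big(D(\omega'\|B_1)-D(\omega\|A_1)\big)+(1-\alpha)\big(D(\omega'\|B_2)-D(\omega\|A_2)\big).$$
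This expression is continuous, convex in $\omega'$ and affine in $\alpha\in[0,1]$. Its minimum over $\omega'$ is negative for $0<\alpha<1$ by \eqref{gibbs}, and for $\alpha=0,1$ because $D(\omega\|A_i)>0$. The claim follows from the minimax theorem.

By compactness, we can find $\delta>0$, a finite open covering $(O_m)$ of the set of states on $H_A$, and states $\omega_m$ on $H_B$ with the following property. For every $(m,i)$, either $\omega_m=B_i$, or there is a number $r=r_{m,i}$ such that
\begin{equation}\label{active}
D(\omega_m\|B_i)+2\delta\leq r\leq D(\tau\|A_i)-\delta,\qquad\tau\in O_m.
\end{equation}
We call $(m,i)$ \emph{active} if $\omega_m\neq B_i$.

Measure each factor of $H_A^{\otimes n}$ with a fixed finite measurement which separates states. Select a state whose distribution of outcomes is closest to the empirical one, and then an index $m$ such that $O_m$ contains a ball of fixed radius (a Lebesgue number of the covering) around that state. This defines permutation invariant operators $M_m\geq0$ with $\sum_mM_m=1$. By Hoeffding's inequality,
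\begin{equation}\label{outside}
\sup_{\tau\notin O_m}\Tr(M_m\tau^{\otimes n})\quad\mbox{is negligible}.
\end{equation}

\emph{Step 2: truncating the input.} The projection onto the symmetric subspace of $(H_A\otimes H_A)^{\otimes n}$ is
$$P_{\rm sym}=d_n\int(\psi\psi^*)^{\otimes n}\,d\psi.$$
Here $d\psi$ is the uniform probability measure on unit vectors, and the dimension $d_n$ grows polynomially. Let $Z$ be the marginal of $P_{\rm sym}/d_n$ on the first copy of $H_A^{\otimes n}$. For every state $\tau$ we have $\tau^{\otimes n}\leq d_nZ$; in particular, $Z$ is invertible. Moreover, $Z$ commutes with $U^{\otimes n}$ for all unitaries $U$, and hence with $\tau^{\otimes n}$.

Let $(m,i)$ be active, and let $T=T_{m,i}$ be the spectral projection of $Z-e^{nr}A_i^{\otimes n}$ for $[0,\infty)$. It is permutation invariant, and
\begin{equation}\label{test}
\Tr(TA_i^{\otimes n})\leq e^{-nr}.
\end{equation}
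For $0<s\leq\frac12$, the two commutation properties of $Z$ give $1-T\leq e^{nrs}(A_i^{\otimes n})^sZ^{-s}$ and $Z^{-s}\tau^{\otimes n}\leq d_n^s(\tau^{\otimes n})^{1-s}$. Therefore
$$\Tr((1-T)\tau^{\otimes n})\leq d_n^s\big(e^{rs}\Tr(A_i^s\tau^{1-s})\big)^n.$$
We have $\Tr(A_i^s\tau^{1-s})=1-sD(\tau\|A_i)+O(s^2)$ uniformly in $\tau$, because $x^{1/2}\log^2x$ is bounded on $(0,1]$. Fixing a small $s$ and using \eqref{active}, we see that
\begin{equation}\label{inside}
\sup_{\tau\in O_m}\Tr((1-T)\tau^{\otimes n})\quad\mbox{is negligible}.
\end{equation}

If $Y$ is a permutation invariant operator on $H_A^{\otimes n}$, then $Y\otimes1$ attains its norm on the symmetric subspace. Indeed, it does so at the vector $(F\otimes1)(\sum_je_j\otimes e_j)^{\otimes n}$, where $F$ is the top eigenprojection of $Y^*Y$ and $(e_j)$ is an orthonormal basis of $H_A$. Hence
\begin{align*}
\|M_m^{1/2}(1-T)\|&=\|(M_m^{1/2}\otimes1)P_{\rm sym}((1-T)\otimes1)\|\\
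&\leq d_n\sup_\tau\big(\Tr(M_m\tau^{\otimes n})\Tr((1-T)\tau^{\otimes n})\big)^{1/2}.
\end{align*}
This is negligible by \eqref{outside} and \eqref{inside}.

\emph{Step 3: truncating the output.} Choose a space $E_0$ and unit vectors $w_m\in H_B^{\otimes n}\otimes E_0$ with $\Tr_{E_0}(w_mw_m^*)=\omega_m^{\otimes n}$. Let $(m,i)$ be active, and put
$$a=\Tr(\omega_m\log\omega_m)+\delta/2,\qquad b=\Tr(\omega_m\log B_i)-\delta/2.$$
Let $P$ be the spectral projection of $\omega_m^{\otimes n}$ for $[0,e^{na}]$, and $R$ that of $B_i^{\otimes n}$ for $[e^{nb},\infty)$. Set $w_{m,i}=(RP\otimes1)w_m$. By Hoeffding's inequality, $\Tr((1-P)\omega_m^{\otimes n})$ and $\Tr((1-R)\omega_m^{\otimes n})$ are negligible, and hence so is $\|w_m-w_{m,i}\|$. By \eqref{active},
\begin{equation}\label{smooth}
\Tr_{E_0}(w_{m,i}w_{m,i}^*)\leq e^{na}R\leq e^{n(a-b)}B_i^{\otimes n}\leq e^{n(r-\delta)}B_i^{\otimes n}.
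\end{equation}

\emph{Step 4: conclusion.} If $(m,i)$ is not active, set $T_{m,i}=1$ and $w_{m,i}=w_m$. Define maps from $H_A^{\otimes n}$ to $H_B^{\otimes n}\otimes E$, where $E=\bigoplus_mE_0\otimes H_A^{\otimes n}$, by
$$Vx=\bigoplus_mw_m\otimes M_m^{1/2}x,\qquad V_ix=\bigoplus_mw_{m,i}\otimes M_m^{1/2}T_{m,i}x.$$
Then $V$ is an isometry, and $\|V-V_i\|$ is negligible by Steps 2 and 3. Moreover,
$$\Tr_E(V_iA_i^{\otimes n}V_i^*)=\sum_m\Tr(M_mT_{m,i}A_i^{\otimes n}T_{m,i})\Tr_{E_0}(w_{m,i}w_{m,i}^*).$$
The inactive terms add up to at most $B_i^{\otimes n}$. Each active term is at most $e^{-n\delta}B_i^{\otimes n}$, by \eqref{test} and \eqref{smooth}. So for a suitable negligible $\eps_n$, the maps $V_i/(1+\eps_n)$ are contractions which satisfy \eqref{dominated}. Take $X_n=V_1^*V_2/(1+\eps_n)^2$.
\end{proof}

The next lemma explains why the range $\cR$ appears in our theorems.

\begin{lem}\label{lem:converse}
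Let $A,B$ be regular pairs and let $\eps>0$. For all large $n$, the set $\cK(A^{\otimes n},B^{\otimes n})$ contains every operator $X$ on $H_A^{\otimes n}$ such that
\begin{equation}\label{slack}
\|X\|_{A^{\otimes n},s,t}\leq e^{-\eps n}N_{s,t}(B)^n,\qquad s,t\in[0,\tfrac12].
\end{equation}
\end{lem}

\begin{proof}
\emph{Step 1: a decomposition.} Let $P_i$ be an eigenprojection of $A_i^{\otimes n}$, with eigenvalue $\lambda_i$. Take a singular value decomposition
$$P_1XP_2=\sum_{j\geq1}\mu_je_{j,1}e_{j,2}^*,\qquad\mu_1\geq\mu_2\geq\dots>0,\qquad P_ie_{j,i}=e_{j,i}.$$
Split this sum into the \emph{pieces} $r\leq j<2r$, where $r=1,2,4,\dots$ does not exceed the rank. Doing so for all $P_1,P_2$, we write $X$ as a sum of pieces whose number is bounded by a polynomial in $n$. With a piece $X'$ we associate the numbers $a_i=r\lambda_i\in[\lambda_i,1]$. We have
\begin{equation}\label{piece}
\|X'\|_{A^{\otimes n},s,t}\leq\mu_ra_1^sa_2^t\leq\|P_1XP_2\|_{A^{\otimes n},s,t}\leq\|X\|_{A^{\otimes n},s,t}.
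\end{equation}

\emph{Step 2: a concave function.} For $a_1,a_2>0$, let $f_n(a_1,a_2)$ be the supremum of $|\langle w_1,w_2\rangle|$ over all finite-dimensional $E$ and all $w_1,w_2\in H_B^{\otimes n}\otimes E$ such that
\begin{equation}\label{admissible}
\|w_i\|\leq1,\qquad a_i\Tr_E(w_iw_i^*)\leq B_i^{\otimes n}.
\end{equation}
Clearly $0<f_n\leq1$. For $u\in\mathbb{R}^2$, put $\phi_n(u)=\frac1n\log f_n(e^{nu_1},e^{nu_2})$. Rescaling $w_i$ shows that $\phi_n$ is nonincreasing and $\frac12$-Lipschitz in each variable. Taking tensor products of vectors shows that
$$f_{n+n'}(a_1a_1',a_2a_2')\geq f_n(a_1,a_2)f_{n'}(a_1',a_2').$$
By Fekete's lemma, $\phi_n$ converges to $\phi=\sup_n\phi_n$. The convergence is locally uniform because of the Lipschitz bound. Since $2\phi_{2n}(\frac{u+v}2)\geq\phi_n(u)+\phi_n(v)$, the function $\phi$ is concave.

We claim that for every $u\in\mathbb{R}^2$ there are $s,t\in[0,\frac12]$ with
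\begin{equation}\label{cramer}
\log N_{s,t}(B)\leq\phi(u)+su_1+tu_2.
\end{equation}
Let $-(s,t)$ be a supergradient of $\phi$ at $u$. Then $s,t\in[0,\frac12]$ and, since $\phi_n\leq\phi$,
$$f_n(a_1,a_2)a_1^sa_2^t\leq e^{n(\phi(u)+su_1+tu_2)},\qquad a_1,a_2>0.$$
Apply Step 1 with $B$ in place of $A$ and with $X=1$. In this case $\langle e_{j,1},e_{j,2}\rangle=\mu_j$. For each piece, the vectors $w_i=r^{-1/2}\bigoplus_{j\leq r}e_{j,i}\in H_B^{\otimes n}\otimes\mathbb{C}^r$ satisfy \eqref{admissible}, so that $\mu_r\leq f_n(a_1,a_2)$. By \eqref{piece} and the triangle inequality, $N_{s,t}(B)^n$ is at most a polynomial in $n$ times $e^{n(\phi(u)+su_1+tu_2)}$. This proves \eqref{cramer}.

\emph{Step 3: conclusion.} Let $X$ satisfy \eqref{slack} and let $X'$ be one of its pieces. The point $u=\frac1n(\log a_1,\log a_2)$ lies in a compact set which depends only on $A$. Use \eqref{piece} and \eqref{slack} with the parameters $s,t$ provided by \eqref{cramer}. For large $n$, independently of $X$ and $X'$, we obtain
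$$\mu_r\leq e^{-\eps n}e^{n\phi(u)}<e^{-\eps n/2}f_n(a_1,a_2).$$
Choose $w_1,w_2$ as in \eqref{admissible} with $|\langle w_1,w_2\rangle|\geq e^{\eps n/2}\mu_r$. With $j$ running over the indices of the piece, put
$$V_1x=\bigoplus_j\langle e_{j,1},x\rangle w_1,\qquad V_2x=\bigoplus_j\frac{\mu_j}{\mu_r}\langle e_{j,2},x\rangle w_2.$$
These maps are contractions. There are at most $r$ indices, so the marginal of $V_iA_i^{\otimes n}V_i^*$ on $H_B^{\otimes n}$ is at most $r\lambda_i\Tr_E(w_iw_i^*)\leq B_i^{\otimes n}$. Finally, $V_1^*V_2=\langle w_1,w_2\rangle X'/\mu_r$. Hence $e^{\eps n/2}X'\in\cK(A^{\otimes n},B^{\otimes n})$. For large $n$ there are fewer than $e^{\eps n/2}$ pieces, and the lemma follows from absolute convexity.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:sample}]
By \eqref{boundary} we have $\Delta(\beta_r)\leq2r$. Fix $r>0$ so small that $\Delta(B\otimes\beta_r)<\Delta(A)$ on $\overline{\cR}$. Lemma \ref{lem:approx} gives $c>0$ and
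$$X_n\in\cK(A^{\otimes n},(B\otimes\beta_r)^{\otimes n})\subset\cK(A^{\otimes n},B^{\otimes n})$$
with $\|1-X_n\|\leq e^{-cn}$ for large $n$. We have two estimates,
$$\|1-X_n\|_{A^{\otimes n},s,t}\leq e^{-cn},\qquad\|1-X_n\|_{A^{\otimes n},s,t}\leq2N_{s,t}(\beta_r)^nN_{s,t}(B)^n.$$
The second follows from Lemma \ref{lem:K}(c) and from $N_{s,t}(A)\leq N_{s,t}(B\otimes\beta_r)$.

The function $N_{s,t}(B)$ is continuous and equals $1$ when $st=0$. So there is $\kappa>0$ such that $N_{s,t}(B)\geq e^{-c/2}$ whenever $\min(s,t)\leq\kappa$. We use the first estimate for these parameters. On $[\kappa,\frac12]^2$ the maximum of $N_{s,t}(\beta_r)$ is smaller than $1$, and we use the second estimate. Altogether, there is $\eps>0$ such that $e^{\eps n}(1-X_n)$ satisfies \eqref{slack} for large $n$. By Lemma \ref{lem:converse} and convexity,
$$\frac1{1+e^{-\eps n}}\,1=\frac{X_n+e^{-\eps n}\cdot e^{\eps n}(1-X_n)}{1+e^{-\eps n}}\in\cK(A^{\otimes n},B^{\otimes n}).$$
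The same then holds for the smaller multiple $(1-e^{-\eps n})1$.
\end{proof}

\section{Proof of Lemma \ref{lem:catalyst}}\label{section:catalyst}

Throughout this section $L$ is a large integer. Consider the commuting pair
$$U_L=(1-L^{-3})\mathbf{1}\oplus L^{-3}\beta_{27L}.$$
We first produce $G_L$ from $U_L$ and $G_{L^7}$. The catalyst is finite-dimensional, and it is so close to a trivial pair that the construction can be iterated infinitely many times.

\begin{lem}\label{lem:level}
There are a regular pair $C_L$ and a unit vector $\Omega_L$ such that
\begin{equation}\label{level}
G_L\otimes C_L\prec U_L\otimes C_L\otimes G_{L^7},
\end{equation}
\begin{equation}\label{weak}
\|C_{L,i}-\Omega_L\Omega_L^*\|_1=O(L^{-1/2}),\qquad\|\log C_{L,1}-\log C_{L,2}\|=O(L^{-1}).
\end{equation}
\end{lem}

The catalyst is a stock of copies of $G_L$ together with a counter. Usually we hand out one copy. On the rare occasions when $U_L$ is informative, we renew the whole stock. To keep the catalyst almost pure, the counter is spread over a wide coherent superposition, an idea familiar from \cite{Aberg}.

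\begin{proof}
\emph{Step 1: the catalyst.} Let $\theta,\gamma,J$ be as in \eqref{GL}, and put $p=L^{-3}$, $m=L^5$. Let $e_0,\dots,e_{2m-1}$ be the standard basis of $\mathbb{C}^{2m}$. On $\mathbb{C}^{2m}\otimes(\mathbb{C}^2)^{\otimes2m}$, consider the unitary
$$W=\sum_{j=0}^{2m-1}e_je_j^*\otimes(e^{\theta J})^{\otimes j}\otimes1^{\otimes(2m-j)}.$$
For a positive matrix $\chi$ on $\mathbb{C}^{2m}$, set
$$\Gamma(\chi)=\big(\chi\otimes\gamma^{\otimes2m},\ W(\chi\otimes\gamma^{\otimes2m})W^*\big).$$
Let $S$ be the shift given by $Se_j=e_{j-1}$ and $Se_0=0$. Let $P$ be the projection onto the span of $e_m,\dots,e_{2m-1}$. Define
$$\xi=\frac1{\sqrt m}\sum_{j=m}^{2m-1}e_j,\qquad\chi_0=\Big(1-\frac1L\Big)\xi\xi^*+\frac P{Lm},\qquad\chi=q\sum_{k\geq0}(1-p)^kS^k\chi_0S^{*k},$$
where $q$ is chosen so that $\Tr\chi=1$. We take $C_L=\Gamma(\chi)$. With $h=\langle e_0,\chi e_0\rangle$ we have
\begin{equation}\label{stationary}
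\chi=(1-p)S\chi S^*+q\chi_0,\qquad q=p+(1-p)h,\qquad h\leq q(1-p)^m\leq qe^{-L^2}.
\end{equation}
The second identity is obtained by taking the trace of the first.

Since $|\langle\xi,S^k\xi\rangle|^2\geq1-2k/m$ and $q\geq p$, we have
$$\langle\xi,\chi\xi\rangle\geq\Big(1-\frac1L\Big)\Big(1-\frac2{pm}\Big)=1-O(L^{-1}).$$
Also, $\|W-1\|\leq2m\theta=2L^{-7}$. This gives the first estimate in \eqref{weak}, with $\Omega_L=\xi\otimes(1,0)^{\otimes2m}$. The terms $k=0$ and $k=m$ show that $\chi\geq p(1-p)^m/(Lm)\geq e^{-2L^2}$. Hence $C_{L,i}\geq e^{-3L^6}$, and
$$\|\log C_{L,1}-\log C_{L,2}\|\leq2\|W-1\|\,\|\log C_{L,1}\|\leq12/L.$$

\emph{Step 2: handing out a copy.} Consider the following operation: apply $S$ to the counter, move the first factor $\mathbb{C}^2$ to the output, and append a new factor in the state $\gamma$. It sends $\Gamma(\chi)$ to $G_L\otimes\Gamma(S\chi S^*)$. Since $S^*S=1-e_0e_0^*$, it fails with the same probability $h$ on both members of $\Gamma(\chi)$.

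We define a channel on $U_L\otimes C_L$ as follows. On the first summand of $U_L$, perform this operation, and in case of failure prepare $\beta_0$. On the second summand, discard $C_L$ and keep $\beta_{27L}$. Writing $\beta_0$ and $\beta_{27L}$ on the same copy of $\mathbb{C}^2$, we obtain
\begin{equation}\label{tick}
\big((1-p)G_L\otimes\Gamma(S\chi S^*)\big)\oplus qX\prec U_L\otimes C_L,
\end{equation}
where $qX=p\beta_{27L}+(1-p)h\beta_0$. By \eqref{stationary},
$$X=\big({\rm diag}(1-\eps,\eps),\ {\rm diag}(\eps,1-\eps)\big),\qquad0<\eps\leq e^{-27L}+e^{-L^2}\leq e^{-26L}.$$

\emph{Step 3: renewing the stock.} Put $Y=G_L\otimes\Gamma(\chi_0)$. We claim that
\begin{equation}\label{renew}
Y\prec X\otimes G_{L^7}.
\end{equation}
Restrict the counter to the range of $P$, where $\chi_0\geq L^{-6}$. Then $Y$ is regular and $Y_i\geq e^{-3L^6}\geq e^{-L^7/2}$. We have $Y_2=e^KY_1e^{-K}$ for a skew-adjoint operator $K$ which is block diagonal with respect to the counter. Its $j$-th block is the sum of $j+1\leq2m$ copies of $\theta J$, acting on different factors. Since $\|\gamma^{-1/2}J\gamma^{1/2}\|\leq e^{L/2}$, it follows that
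$$\|K\|\leq2L^{-7},\qquad\|Y_1^{-1/2}KY_1^{1/2}\|\leq\|\chi_0^{-1/2}\|\cdot2m\theta e^{L/2}\leq e^{L/2}.$$
Let $T=\sum_{k=0}^{24}K^k/k!$. Then $\|T-e^K\|\leq\delta:=(2L^{-7})^{25}$. Both $Y_1^{-1/2}TY_1^{1/2}$ and $Y_1^{-1/2}T^*Y_1^{1/2}$ have norm at most $e^{12L+1}$. As $T^*$ commutes with $e^K$, we get
$$TY_1T^*\leq e^{25L}Y_1,\qquad T^*Y_2T\leq e^{25L}Y_2.$$

Choose a unit vector $y_1\in H_Y\otimes E$ with marginal $Y_1$, and put $y_2=(e^K\otimes1)y_1$. Define $V_1,V_2:\mathbb{C}^2\to H_Y\otimes(E\oplus E)$ by
$$V_1(a,b)=ay_1\oplus b(T\otimes1)y_1,\qquad V_2(a,b)=a(T^*\otimes1)y_2\oplus by_2.$$
Then $\|V_i\|\leq1+\delta$ and $V_1^*V_2=\zeta1$, where $\zeta=\langle(T\otimes1)y_1,y_2\rangle$ satisfies $|\zeta|\geq1-\delta$. The marginal of $V_iX_iV_i^*$ on $H_Y$ is at most $(1+\eps e^{25L})Y_i\leq(1+\delta)^2Y_i$. Hence $\cK(X,Y)$ contains $\zeta(1+\delta)^{-2}1$, and so it contains $(1-3\delta)1$. For large $L$ we have $3\delta\leq\frac18(L^7)^{-24}$, and \eqref{renew} follows from Lemma \ref{lem:helper}.

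Now tensor \eqref{tick} with $G_{L^7}$. Discard $G_{L^7}$ on the first summand, apply \eqref{renew} on the second, and add the results. By \eqref{stationary}, the outcome is
$$(1-p)G_L\otimes\Gamma(S\chi S^*)+qG_L\otimes\Gamma(\chi_0)=G_L\otimes C_L.$$
This proves \eqref{level}.
\end{proof}

It remains to produce all the commuting pairs we need from $\beta_1$. We use a geometric series of convolution powers, in the spirit of \cite{RS,PST}.

\begin{lem}\label{lem:classical}
Let $U=({\rm diag}(p_j),{\rm diag}(q_j))$ be a pair such that all $p_j,q_j$ are positive and all $\ell_j=\log(p_j/q_j)$ are integers. Suppose that
$$\sum_j(p_j+q_j)|\ell_j|<\kappa:=\tanh\tfrac12,\qquad\sum_j(p_j+q_j)\ell_j^2<\infty.$$
Then $U\otimes C\prec\beta_1\otimes C$ for some tame pair $C$.
\end{lem}

\begin{proof}
For positive diagonal trace class operators $X=(X_1,X_2)$, put $m_X(t)=\Tr\min(X_1,tX_2)$. By Blackwell's theorem on dichotomies \cite{Blackwell}, two diagonal pairs satisfy $Y\prec X$ as soon as $m_X(t)\leq m_Y(t)$ for all $t>0$.

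For $k\in\mathbb{Z}$, put $F_X(k)=\min(1,e^k)-m_X(e^k)$. A direct computation gives $F_{\beta_1}=\kappa\delta_0$, where $\delta_0$ is the unit mass at $0$, and
$$0\leq F_U(k)\leq\sum_{\ell_j>k}p_j\quad(k\geq0),\qquad0\leq F_U(k)\leq e^k\sum_{\ell_j<k}q_j\quad(k<0).$$
With the submultiplicative weight $w(k)=\max(1,e^{-k})$, we therefore have $\sum_kw(k)F_U(k)<\kappa$ and $\sum_k|k|w(k)F_U(k)<\infty$. Consequently, the sequence $\nu=\sum_{n\geq0}(F_U/\kappa)^{*n}$ satisfies
$$\sum_k(1+|k|)w(k)\nu(k)<\infty,\qquad(F_{\beta_1}-F_U)*\nu=\kappa\delta_0.$$
Let $C=({\rm diag}(\nu(k)),{\rm diag}(e^{-k}\nu(k)))$, where $k$ runs over the support of $\nu$. Since $m_{X\otimes C}(e^k)=\sum_l\nu(l)m_X(e^{k-l})$, we get
$$m_{U\otimes C}(e^k)-m_{\beta_1\otimes C}(e^k)=\kappa\delta_0(k)\geq0,\qquad k\in\mathbb{Z}.$$
Both functions are affine on every interval $[e^k,e^{k+1}]$, so $m_{\beta_1\otimes C}\leq m_{U\otimes C}$ everywhere. Normalizing $C_1$ and $C_2$ only rescales the variable and the values of both functions, and it makes $C$ a tame pair.
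\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:catalyst}]
Put $L_k=L^{7^k}$ for $k\geq0$, and
$$C^{[N]}=\bigotimes_{k<N}C_{L_k},\qquad U^{[N]}=\bigotimes_{k<N}U_{L_k}.$$
By \eqref{level} and induction,
\begin{equation}\label{chain}
G_L\otimes C^{[N]}\prec U^{[N]}\otimes C^{[N]}\otimes G_{L_N}.
\end{equation}

Form the infinite tensor product of the spaces of the pairs $C_{L_k}$ along the vectors $\Omega_{L_k}$, and regard each finite product as a subspace of it. By \eqref{weak}, $\|C_i^{[N+1]}-C_i^{[N]}\|_1=O(L_N^{-1/2})$. So $C^{[N]}$ converges in the trace norm to a pair $C'$. For every $N$, the state $C'_i$ is the tensor product of the invertible matrix $C_i^{[N]}$ with a state on the remaining factors. Its support projection therefore commutes with all operators acting on finitely many factors. These act irreducibly, so $C_i'$ is injective. By \eqref{weak} and the additivity and lower semicontinuity of the relative entropy, both relative entropies of $C'$ are at most $\sum_kO(L_k^{-1})$. Thus $C'$ is tame.

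In the same way, using the vectors which span the summands $\mathbf{1}$, the pairs $U^{[N]}$ converge to a diagonal pair $U$. Its logarithmic ratio is $\ell=\sum_k\ell^{(k)}$. Under either $U_1$ or $U_2$, the variables $\ell^{(k)}\in\{0,\pm27L_k\}$ are independent, and
$$\mathbb{E}|\ell^{(k)}|=27L_k^{-2},\qquad\mathbb{E}|\ell^{(k)}|^2=27^2L_k^{-1}.$$
For large $L$, Lemma \ref{lem:classical} gives a tame pair $C''$ with $U\otimes C''\prec\beta_1\otimes C''$.

The relation $\prec$ passes to trace norm limits. Indeed, suppose that channels $\Lambda_N$ send $X^{[N]}$ to $Y^{[N]}$, where $X^{[N]}\to X$ and $Y^{[N]}\to Y$. Let $\Lambda$ be a cluster point of $(\Lambda_N)$ for pointwise weak$^*$ convergence, with $\mathcal{L}_1$ viewed as the dual of the compact operators. Then $\Lambda$ is completely positive, does not increase the trace, and sends $X$ to $Y$. Adding the map $Z\mapsto(\Tr Z-\Tr\Lambda(Z))Y_1$, which vanishes on $X_1$ and $X_2$, turns it into a channel.

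Both members of $G_{L_N}$ converge to the same rank one projection. So \eqref{chain} gives $G_L\otimes C'\prec U\otimes C'$ in the limit, and
$$G_L\otimes C'\otimes C''\prec U\otimes C'\otimes C''\prec\beta_1\otimes C'\otimes C''.$$
The tame pair $C=C'\otimes C''$ has the required property.
\end{proof}

\end{document}
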